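\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\title{The minimal entropy problem for Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Katok and of Besson, Courtois and Gallot, a negatively curved locally symmetric metric on a closed manifold has the least entropy among Riemannian metrics of the same volume. We prove that the corresponding statement for Finsler metrics and the Holmes--Thompson volume is false on every such manifold, in every dimension $n\geq 2$, even for reversible metrics $C^\infty$-close to the symmetric one. In fact no Finsler metric with Anosov geodesic flow is a local minimiser. This answers a question of Abbondandolo, Alves, Sa\u{g}lam and Schlenk. On orientable surfaces of higher genus we determine the minimal normalised volume entropy to within five per cent, for reversible and for general Finsler metrics, and show that these two minimal values are different.
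\end{abstract}

\section{Introduction}

This paper concerns the question of which geodesic flow on a given manifold is the least chaotic, once the volume has been fixed. For Riemannian metrics on a negatively curved locally symmetric space the answer is the symmetric metric. We show that the answer changes when Finsler metrics are allowed and volume is measured symplectically, and on surfaces we estimate by how much it changes.

\subsection{Definitions and history of the problem}

Let $Q$ be a closed connected manifold of dimension $n\geq 2$. A \textit{Finsler metric} on $Q$ is a function $F:TQ\to[0,\infty)$ which is fibrewise positively homogeneous of degree one and such that, away from the zero section, $F^2$ is smooth and has positive definite fibrewise Hessian. It is \textit{reversible} if $F(-v)=F(v)$. Its unit co-ball at $q\in Q$ is
\[
K_q=\{p\in T_q^*Q \ ; \ p(v)\leq F(v) \mbox{ for all } v\in T_qQ\}.
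\]
The \textit{Holmes--Thompson volume} $\vol(F)$ is the symplectic volume of $\bigcup_q K_q$ divided by the volume $v_n$ of the Euclidean unit $n$-ball. Up to a dimensional constant it is the contact volume of the geodesic flow. The \textit{Busemann--Hausdorff volume} $\vol^{BH}(F)$ is the integral of the density that gives volume $v_n$ to each unit ball $\{F\leq1\}\cap T_qQ$. For a Riemannian metric both are the usual volume.

We write $h_{top}(F)$ for the topological entropy of the geodesic flow. The \textit{volume entropy} is
\[
h_{vol}(F)=\lim_{r\to\infty}\frac1r\log\sharp\{\gamma\in\pi_1(Q)\ ;\ d_F(o,\gamma o)\leq r\},
\]
where $d_F$ is the (possibly asymmetric) distance on the universal cover and $o$ is any point. Manning's inequality $h_{vol}\leq h_{top}$ holds for Finsler metrics \cite[Theorem A.2]{AASS}, and is an equality for Riemannian metrics of negative curvature \cite{Man}. The \textit{normalised entropies}
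\[
\hh_{top}(F)=\vol(F)^{1/n}\,h_{top}(F),\qquad \hh_{vol}(F)=\vol(F)^{1/n}\,h_{vol}(F)
\]
do not change when $F$ is rescaled.

Suppose that $Q$ carries a locally symmetric metric $g_0$ of negative curvature, and denote by $\hh(g_0)$ the common value of its two normalised entropies. Katok \cite{Kat} for $n=2$, and Besson, Courtois and Gallot \cite{BCG1} for $n\geq3$, proved that $\hh_{vol}(g)\geq\hh(g_0)$ for every Riemannian metric $g$. An extension to Finsler metrics was conjectured in \cite{BCG2}. Its meaning depends on the choice of a volume. For reversible metrics of negative flag curvature and $n\geq 3$, Boland and Newberger \cite{BN} obtained the inequality for the Busemann--Hausdorff volume up to a factor which measures the eccentricity of $F$; see \cite{ABC} for the case of Hilbert metrics. Verovic \cite{Ver} showed that the analogous statement fails for locally symmetric spaces of higher rank, by means of invariant Finsler metrics. In rank one every invariant Finsler metric is a multiple of $g_0$, so that this method is not available.

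The Holmes--Thompson version was studied by Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite{AASS}. Put
\[
\kappa(Q)=\inf_{F}\frac{\hh_{vol}(F)}{\hh(g_0)},\qquad
\kappa_{rev}(Q)=\inf_{F\ \mathrm{reversible}}\frac{\hh_{vol}(F)}{\hh(g_0)}.
\]
They proved that these numbers are bounded below by positive constants depending only on $n$. For surfaces their bounds read
\begin{equation}\label{old}
0.398\ldots=\frac{1}{\sqrt{2\pi}}\leq\kappa(Q)\leq1,\qquad 0.797\ldots=\sqrt{\frac2\pi}\leq\kappa_{rev}(Q)\leq1 .
\end{equation}
They ask whether the lower bounds can be replaced by $1$, that is, whether some Finsler metric has smaller normalised entropy than $g_0$ \cite[Section 1.2]{AASS}, and they pose the corresponding minimal entropy problem in all dimensions. They also leave open whether their lower bound for irreversible metrics remains valid for the Busemann--Hausdorff volume \cite[Section 1.3]{AASS}.

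\subsection{Main results}

The entropy of an Anosov flow is the growth rate of the number of its closed orbits. To lower it one need not make all closed orbits longer. It suffices to make them longer on average, provided that the gain outweighs the fluctuations from one orbit to another. Our first result says that this can always be done at no cost in volume.

\begin{theorem}\label{thm1}
Let $F$ be a Finsler metric on $Q$ whose geodesic flow is Anosov. There is a smooth family of Finsler metrics $F_\epsilon$, with $F_0=F$ and reversible if $F$ is, such that
\[
\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}\log\hh_{top}(F_\epsilon)<0 .
\]
In particular $F$ is not a local minimiser of $\hh_{top}$ in the $C^\infty$-topology.
\end{theorem}

Applied to $g_0$, this answers the question of \cite{AASS} in every dimension.

\begin{theorem}\label{thm2}
Let $(Q,g_0)$ be a closed locally symmetric space of negative curvature and of dimension $n\geq2$. Every $C^\infty$-neighbourhood of $g_0$ contains a reversible Finsler metric $F$ with
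\[
\hh_{vol}(F)\leq\hh_{top}(F)<\hh(g_0).
\]
\end{theorem}

Being close to $g_0$, these metrics have negative flag curvature. Theorem~\ref{thm2} should be compared with a result of Cossarini and Sabourau \cite{CS}: on a surface, a reversible Finsler metric whose marked length spectrum dominates that of $g_0$ has area at least that of $g_0$. On surfaces it is therefore essential that we lengthen closed geodesics only on average.

The gain in Theorem~\ref{thm2} is not explicit. For surfaces we can improve all four bounds in \eqref{old}.

\begin{theorem}\label{thm3}
For every closed orientable surface $Q$ of genus at least $2$,
\begin{align*}
0.826\ldots=\frac{3\sqrt3}{2\pi}&\leq\kappa(Q)\leq\frac{\sqrt3}{\pi}\log\frac{5+\sqrt{21}}{2}=0.863\ldots,\\
0.900\ldots=\frac{2\sqrt2}{\pi}&\leq\kappa_{rev}(Q)\leq\frac{\sqrt5}{\pi}\log(2+\sqrt3)=0.937\ldots.
\end{align*}
In particular $\kappa(Q)<\kappa_{rev}(Q)<1$.
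\end{theorem}

The second question of \cite{AASS} mentioned above also has a negative answer, for an elementary reason.

\begin{theorem}\label{thm4}
On every closed manifold $Q$, the infimum of $\vol^{BH}(F)^{1/n}\,h_{top}(F)$ over all, not necessarily reversible, Finsler metrics is zero.
\end{theorem}

\noindent\textbf{Organization of the paper.} Section~\ref{sec2} contains a formula for the second derivative of the entropy, which is used in Section~\ref{sec3} to prove Theorems~\ref{thm1} and~\ref{thm2}. The lower bounds of Theorem~\ref{thm3} are proved in Section~\ref{sec4} and the upper bounds in Section~\ref{sec5}. Theorem~\ref{thm4} is proved in Section~\ref{sec6}. Section~\ref{sec7} lists some problems that remain.

\medskip
\noindent\textbf{Remark:} For reversible metrics one has $\vol\leq\vol^{BH}$. Theorem~\ref{thm2} therefore does not disprove the conjecture of \cite{BCG2} for reversible metrics normalised by the Busemann--Hausdorff volume.

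\section{Periods of closed orbits and the second derivative of the entropy}\label{sec2}

Let $F$ be a Finsler metric with Anosov geodesic flow. We denote by $M=\bigcup_q\partial K_q$ its unit cosphere bundle and by $\lambda$ the restriction to $M$ of the form $p\,dq$. Put $\omega=d\lambda$ and $\xi=\ker\lambda$. The Legendre transform identifies the geodesic flow with the flow $\phi^t$ of the Reeb vector field $R$ of $\lambda$.

Since $\phi^t$ preserves $\lambda$, its stable and unstable bundles satisfy $\xi=E^s\oplus E^u$, and $\omega$ vanishes on each of them. We write $Z=Z^s+Z^u$ for $Z\in\xi$. For an auxiliary Riemannian metric on $M$ there are $C_0,a>0$ with
\begin{equation}\label{anosov}
\|D\phi^t|_{E^s}\|\leq C_0e^{-at},\qquad\|D\phi^{-t}|_{E^u}\|\leq C_0e^{-at}\qquad(t\geq0).
\end{equation}
The flow preserves a volume on the connected manifold $M$, so it is transitive.

Let $f\in C^\infty(M)$. For small $\epsilon$ the hypersurface $\{(1+\epsilon f(x))x\ ;\ x\in M\}\subset T^*Q$ is the unit cosphere bundle of a Finsler metric $F_\epsilon$. Its geodesic flow is conjugate to the flow of the Reeb vector field $R_\epsilon$ of
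\[
\lambda_\epsilon=(1+\epsilon f)\lambda .
\]
If $\mathcal L$ denotes the Liouville probability measure on $M$, then
\begin{equation}\label{volume}
\vol(F_\epsilon)=\vol(F)\int_M(1+\epsilon f)^n\,d\mathcal L .
\end{equation}
If $F$ is reversible, the involution $\iota(q,p)=(q,-p)$ acts on $M$, and $F_\epsilon$ is reversible whenever $f\circ\iota=f$. We put $h(\epsilon)=h_{top}(F_\epsilon)$.

We use three standard facts about the transitive Anosov flow $\phi^t$.
\begin{itemize}
\item[(A)] There is a unique measure of maximal entropy $m$. It has full support and is a weak limit of convex combinations of measures carried by closed orbits \cite{Bow,PP}.
\item[(B)] For every $\alpha\in(0,1)$ the pressure $P$ is real analytic on the H\"older space $C^\alpha(M)$. At a constant function its first derivative is $g\mapsto\int g\,dm$, and its second derivative is the variance $\Var(g)$, which is thus a bounded quadratic form on $C^\alpha(M)$. The variance does not change if one adds to $g$ a constant, or a H\"older function whose integral over every closed orbit vanishes \cite{PP}.
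\item[(C)] There are $\alpha>0$ and a $C^2$ curve $\epsilon\mapsto\tau_\epsilon\in C^\alpha(M)$ with $\tau_0=1$ and the following properties. For each closed orbit $\gamma$ of $R$, its continuation $\gamma_\epsilon$ as a closed orbit of $R_\epsilon$ has period $\int_\gamma\tau_\epsilon\,dt$, and $h(\epsilon)$ is the solution of $P(-h(\epsilon)\tau_\epsilon)=0$ \cite{LMM,KKPW}.
\end{itemize}

Let $Z_f$ be the section of $\xi$ defined by $\omega(Z_f,\cdot)=df$ on $\xi$. For continuous sections $Z_1,Z_2$ of $\xi$ we set
\begin{equation}\label{B}
\mathcal B(Z_1,Z_2)=\int_0^\infty\!\!\int_M\omega\big(Z_1^u(\phi^tx),\,D\phi^tZ_2^s(x)\big)\,dm(x)\,dt .
\end{equation}
By \eqref{anosov} this bilinear form is bounded for the supremum norm.

Second derivatives of the entropy were computed from (B) and (C) by Pollicott \cite{Pol}, and used for Riemannian deformations of hyperbolic metrics by Flaminio \cite{Fla}. We need the following version for contact forms.

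\begin{proposition}\label{second}
For every $f\in C^\infty(M)$,
\[
(\log h)''(0)=h(0)\Var(f)+\Big(\int f\,dm\Big)^2-2\,\mathcal B(Z_f,Z_f).
\]
\end{proposition}

\begin{proof}
Write $Z=Z_f$.

\step{1} The displacement of a closed orbit.

Differentiating $i_{R_\epsilon}d\lambda_\epsilon=0$ at $\epsilon=0$ we find
\[
i_{\dot R}\,\omega+df(R)\lambda-df=0,\qquad\mbox{where }\dot R=\partial_\epsilon R_\epsilon|_{\epsilon=0}.
\]
Hence the $\xi$-component of $\dot R$ is $Z$.

Let $\gamma$ be a closed orbit of $R$. It is hyperbolic, so $\gamma_\epsilon$ depends smoothly on $\epsilon$. We parametrise these curves so that the variation field $Y=\partial_\epsilon\gamma_\epsilon|_{\epsilon=0}$ takes values in $\xi$. Linearising the condition that $\gamma_\epsilon$ is tangent to $R_\epsilon$ shows that the Lie derivative $L_RY$ equals $\dot R$ up to a multiple of $R$. As the flow preserves $\xi$, this means that $L_RY=Z$ along $\gamma$. By \eqref{anosov} the only bounded solution in $\xi$ of this equation is the restriction to $\gamma$ of
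\begin{equation}\label{Y}
Y(x)=\int_0^\infty D\phi^tZ^s(\phi^{-t}x)\,dt-\int_0^\infty D\phi^{-t}Z^u(\phi^tx)\,dt .
\end{equation}
This formula defines a continuous section of $\xi$ on all of $M$.

\step{2} The variation of its period.

The period of $\gamma_\epsilon$ is $T(\epsilon)=\int_{\gamma_\epsilon}\lambda_\epsilon$. Because $\gamma_\epsilon$ is tangent to $\ker d\lambda_\epsilon$, moving the curve does not change this integral to first order. So $T'(\epsilon)=\int_{\gamma_\epsilon}f\lambda$ for all small $\epsilon$. Since $d(f\lambda)(Y,R)=df(Y)=\omega(Z,Y)$, we obtain
\begin{equation}\label{periods}
T'(0)=\int_\gamma f\,dt,\qquad T''(0)=\int_\gamma\omega(Z,Y)\,dt .
\end{equation}
Now $\omega(Z,Y)=\omega(Z^u,Y^s)+\omega(Z^s,Y^u)$. Insert \eqref{Y} and use the invariance of $\omega$ and $m$. Each of the two terms has integral $\mathcal B(Z,Z)$, and therefore
\begin{equation}\label{mean}
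\int\omega(Z,Y)\,dm=2\,\mathcal B(Z,Z).
\end{equation}

\step{3} The variation of the entropy.

Let $\dot\tau$ and $\ddot\tau$ be the first two derivatives of $\tau_\epsilon$ at $0$. By (C) and \eqref{periods}, $\dot\tau$ has the same integrals over closed orbits as $f$, and $\ddot\tau$ has the same integrals as $\omega(Z,Y)$. From (A), (B) and \eqref{mean} we get
\[
\int\dot\tau\,dm=\int f\,dm,\qquad\Var(\dot\tau)=\Var(f),\qquad\int\ddot\tau\,dm=2\,\mathcal B(Z,Z).
\]
By the implicit function theorem $h$ is $C^2$. Differentiating $P(-h\tau_\epsilon)=0$ once and twice at $\epsilon=0$ gives
\[
h'=-h\int\dot\tau\,dm,\qquad h''=h^2\Var(\dot\tau)-2h'\int\dot\tau\,dm-h\int\ddot\tau\,dm .
\]
The proposition follows, since $(\log h)''=h''/h-(h'/h)^2$.
\end{proof}

By \eqref{volume}, the second derivative of $\frac1n\log\vol(F_\epsilon)$ at $0$ is at most $(n-1)\|f\|_\infty^2$. Combining this with Proposition~\ref{second} and with (B) for $\alpha=\frac12$, we obtain a constant $C$, depending only on $F$, such that
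\begin{equation}\label{key}
\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}\log\hh_{top}(F_\epsilon)\leq C\,\|f\|_{C^{1/2}}^2-2\,\mathcal B(Z_f,Z_f).
\end{equation}

\section{Oscillating perturbations of Anosov Finsler metrics}\label{sec3}

The last term of \eqref{key} involves a full derivative of $f$, and the other term only half a derivative. We make the last term dominate, with the correct sign, by letting $f$ oscillate rapidly in a well chosen direction inside a small flow box.

\begin{proof}[Proof of Theorem~\ref{thm1}]
\mbox{}

\step{1} The direction of oscillation.

Choose a point $x_0\in M$ which is not periodic. The form $\omega$ pairs $E^u$ and $E^s$ non-degenerately, so there is $W_0\in\xi_{x_0}$ with $\omega(W_0^u,W_0^s)=2$. Take a small closed disc $D$ centred at $x_0$ and transverse to the flow, and $\delta>0$ such that $(r,w)\mapsto\phi^r(w)$ embeds $[-\delta,\delta]\times D$ in $M$. On this flow box choose a smooth function $\theta$, independent of $r$, with $d\theta_{x_0}=\omega(W_0,\cdot)$.

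Let $W=Z_\theta$. Inside the box $W$ is invariant under the flow, and hence so are $W^s$ and $W^u$. After shrinking $D$ we have, on the whole box,
\begin{equation}\label{sign}
\omega(W^u,W^s)\geq1 .
\end{equation}

If $F$ is not reversible, put $\Sigma=D$. If $F$ is reversible, we take the box disjoint from its image under $\iota$, put $\Sigma=D\cup\iota(D)$, and extend $\theta$ to the second box by $\theta\circ\iota=\theta$. We have $\iota^*\omega=-\omega$ and $\iota\circ\phi^t=\phi^{-t}\circ\iota$. Thus $\iota$ exchanges $E^s$ and $E^u$, and on the second box $Z_\theta$ equals $-\iota_*W$. Since
\[
\omega(\iota_*W^s,\iota_*W^u)=-\omega(W^s,W^u)=\omega(W^u,W^s),
\]
inequality \eqref{sign} holds for $W=Z_\theta$ on both boxes.

\step{2} Making the returns late.

By \eqref{anosov} there is $C_1$ such that
\begin{equation}\label{decay}
\big|\omega\big(W^u(\phi^tx),D\phi^tW^s(x)\big)\big|\leq C_1e^{-at}
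\end{equation}
whenever $t\geq0$ and both $x$ and $\phi^tx$ lie in the boxes. This remains true if $D$ is shrunk further. Fix $T>2\delta$ so large that
\begin{equation}\label{T}
C_1\sum_{j\geq1}e^{-a(jT-2\delta)}\leq\frac18 .
\end{equation}
The point $x_0$ is not periodic. In the reversible case its orbit also misses $\iota(x_0)$, for $\phi^t(x_0)=\iota(x_0)$ would make $\phi^{t/2}(x_0)$ a fixed point of $\iota$. We may therefore shrink $D$ so that any two visits of an orbit to $\Sigma$ are at least a time $T$ apart.

On the boxes $m=dr\times\nu$, where $\nu$ is a finite measure on $\Sigma$. The first return map $\mathcal R$ of $\Sigma$ is defined $\nu$-almost everywhere and preserves $\nu$.

\step{3} The perturbation.

Let $b\geq0$ be a smooth even function supported in $(-\delta,\delta)$ with $\int b=1$. Let $\psi\geq0$ be a smooth function supported in the interior of $\Sigma$, with $\psi(x_0)>0$, and invariant under $\iota$ in the reversible case. Since $m$ has full support,
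\[
I=\int_\Sigma\psi^2\,d\nu>0 .
\]
For each $N\geq1$ choose $\alpha_N\in\{0,\frac\pi2\}$ with $\int\psi^2\sin^2(N\theta+\alpha_N)\,d\nu\geq I/2$, and define
\[
f_N=b(r)\psi(w)\cos(N\theta+\alpha_N),\qquad V_N=b(r)\psi(w)\sin(N\theta+\alpha_N)\,W ,
\]
both extended by zero to $M$. In the reversible case $f_N\circ\iota=f_N$. As $N\to\infty$ we have $\|f_N\|_{C^{1/2}}^2=O(N)$, and $Z_{f_N}=-NV_N+O(1)$ in the supremum norm. Hence
\begin{equation}\label{expand}
\mathcal B(Z_{f_N},Z_{f_N})=N^2\,\mathcal B(V_N,V_N)+O(N).
\end{equation}

\step{4} We claim that $\mathcal B(V_N,V_N)\geq I/8$.

The integrand in \eqref{B} vanishes unless $x=\phi^r(w)$ and $\phi^t(x)=\phi^{r'}(\mathcal R^jw)$, where $w\in\Sigma$, $r,r'\in[-\delta,\delta]$, and $j\geq0$ counts the returns made in between.

If $j=0$, then $r'\geq r$ and $D\phi^tW^s(x)=W^s(\phi^tx)$. Since $\iint_{r\leq r'}b(r)b(r')\,dr\,dr'=\frac12$, inequality \eqref{sign} shows that this part of the integral is at least
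\[
\frac12\int_\Sigma\psi^2\sin^2(N\theta+\alpha_N)\,d\nu\geq\frac I4 .
\]
If $j\geq1$, then $t\geq jT-2\delta$. By \eqref{decay} and the Cauchy--Schwarz inequality, the corresponding part has absolute value at most
\[
C_1e^{-a(jT-2\delta)}\int_\Sigma\psi\cdot(\psi\circ\mathcal R^j)\,d\nu\leq C_1e^{-a(jT-2\delta)}\,I .
\]
The claim now follows from \eqref{T}.

\step{5} End of the proof.

By \eqref{expand} and Step 4, the right hand side of \eqref{key} for $f=f_N$ is at most $-\frac14IN^2+O(N)$. We fix $N$ so large that it is negative. For the resulting family, and for every sufficiently small $\epsilon>0$, at least one of $F_\epsilon$ and $F_{-\epsilon}$ has smaller normalised entropy than $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The metric $g_0$ is reversible and its geodesic flow is Anosov. Theorem~\ref{thm1} gives reversible metrics $F$ arbitrarily close to $g_0$ with $\hh_{top}(F)<\hh(g_0)$. The other inequality is Manning's.
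\end{proof}

\noindent\textbf{Remark:} On a hyperbolic surface $\omega(W^u,W^s)$ is negative when $W$ is vertical and positive when $W$ is horizontal. A function which oscillates along the base, such as a conformal factor, has vertical $Z_f$ and shortens the typical closed geodesic, in agreement with Katok's theorem. The functions $f_N$ oscillate along the fibres. This is impossible for Riemannian deformations, for which $f$ is a quadratic form on each fibre.

\section{A lower bound for the entropy of Finsler surfaces}\label{sec4}

In this section $Q=\Gamma\backslash\mathbb H^2$ is a closed oriented hyperbolic surface with Euler characteristic $\chi$, so that $\hh(g_0)^2=2\pi|\chi|$. The lower bounds of Theorem~\ref{thm3} are equivalent to the following statement.

\begin{proposition}\label{lower}
Every Finsler metric $F$ on $Q$ satisfies
\[
h_{vol}(F)^2\,\vol(F)\geq\frac{2c}{\pi}\,|\chi|,
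\]
with $c=\frac{27}4$ in general and $c=8$ if $F$ is reversible.
\end{proposition}

The proof is a calibration argument. Exponentially decaying weights were used in this way by Gromov \cite{Gro} and by Besson, Courtois and Gallot \cite{BCG1}. Calibrations of Finsler surfaces based on a cyclic order are due to Ivanov \cite{Iva} and to Burago and Ivanov \cite{BI}, and the next lemma is close to the convex geometric estimates of these two papers. We write $|K|$ for the area of $K\subset\mathbb R^2$.

\begin{lemma}\label{polygon}
Let $K\subset\mathbb R^2$ be a convex body, $\zeta_1,\ldots,\zeta_l\in K$, and $p_1,\ldots,p_l\geq0$ with $\sum p_i=1$. Put $\bar\zeta=\sum p_i\zeta_i$. Then
\[
\Big|\sum_{i<j}p_ip_j\det(\zeta_i-\bar\zeta,\zeta_j-\bar\zeta)\Big|\leq\frac{|K|}{2c},
\]
with $c=\frac{27}4$ in general and $c=8$ if $K$ is centrally symmetric.
\end{lemma}

\begin{proof}
The vectors $e_i=p_i(\zeta_i-\bar\zeta)$ are the edges of a closed polygon, and the sum in the lemma is twice its signed area. Reversing the order of the edges changes the sign of this area. It is therefore enough to bound the area of a polygon $\Pi$ whose edges are the $e_i$, in an order which maximises the signed area. Any three vertices of $\Pi$, taken in order, are positively oriented or collinear. Indeed, otherwise we could increase the area by exchanging the chain of edges from the first vertex to the second with the chain from the second to the third. So $\Pi$ is convex or has zero area.

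Enlarging $K$ by a homothety of ratio arbitrarily close to $1$, we may assume that $\bar\zeta$ is an interior point. Let $B$ be the polar body of $K-\bar\zeta$. Its support function satisfies $h_B(e_i)\leq p_i$. The number $\frac12\sum h_B(e_i)\leq\frac12$ is the mixed area of $\Pi$ and a rotated copy of $B$, so Minkowski's inequality \cite{Sch} gives $|\Pi|\,|B|\leq\frac14$.

Finally $|K|\,|B|\geq c$ by Mahler's inequalities in the plane \cite{Mah,Sch}. In the symmetric case we use here that the area of the polar body is smallest when the pole is the centre of $K$. Hence $2|\Pi|\leq|K|/(2c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
\mbox{}

\step{1} A two-form on the space of measures.

Let $S=\partial\mathbb H^2$, and let $\ori(a_0,a_1,a_2)\in\{-1,0,1\}$ be the cyclic orientation of a triple of points of $S$, which is $0$ if two of them coincide. For finite signed measures $\sigma_1,\sigma_2$ on $S$ of total mass zero, put
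\[
\Omega(\sigma_1,\sigma_2)=\iint\ori(a_0,a_1,a_2)\,d\sigma_1(a_1)\,d\sigma_2(a_2).
\]
By the cocycle identity for $\ori$, a change of $a_0$ adds to the integrand a function of $a_1$ and a function of $a_2$. So $\Omega$ does not depend on $a_0$. It is thus a bounded antisymmetric bilinear form which is invariant under $\Gamma$.

Let $x\mapsto\mu_x$ be a $\Gamma$-equivariant map from $\mathbb H^2$ to the probability measures on $S$, smooth for the total variation norm. The two-form $\mu^*\Omega$ descends to $Q$, and we claim that
\begin{equation}\label{euler}
\int_Q\mu^*\Omega=|\chi| .
\end{equation}
If $\mu$ and $\mu'$ are two such maps, then $\mu^*\Omega-\mu'^*\Omega$ is the differential of the $\Gamma$-invariant one-form $\frac12\Omega(\mu-\mu',d\mu+d\mu')$. So it suffices to check \eqref{euler} for the visual measures. Parametrise $S$ by the angle $a$ seen from $x$. The derivatives of the visual measure along a positive orthonormal frame at $x$ are $\cos a\,\frac{da}{2\pi}$ and $\sin a\,\frac{da}{2\pi}$, and on them $\Omega$ takes the value
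\[
\frac1{4\pi^2}\iint_{0<a_1<a_2<2\pi}\sin(a_2-a_1)\,da_1\,da_2=\frac1{2\pi}.
\]
The hyperbolic area of $Q$ is $2\pi|\chi|$, and \eqref{euler} follows.

\step{2} Measures adapted to $F$.

Fix $s>s_0>h_{vol}(F)$ and let $w_0(y)=e^{-s_0d_F(o,y)}$. Almost everywhere, $-dw_0(v)\leq s_0F(v)\,w_0$ for all tangent vectors $v$. Let
\[
w(x)=\int_{\mathbb H^2}k(x,y)\,w_0(y)\,dy,
\]
where $k\geq0$ is a non-zero smooth kernel which depends only on the hyperbolic distance between $x$ and $y$, and vanishes when this distance exceeds $\rho$.

Given $v\in T_x\mathbb H^2$, let $V$ be the Killing field with $V(x)=v$ and $\nabla V(x)=0$. Since $k$ is invariant under isometries, $dw(v)=\int k(x,y)\,dw_0(V(y))\,dy$. If $\rho$ is small enough, compactness of $Q$ gives $s_0F(V(y))\leq sF(v)$ on the support of $k(x,\cdot)$, for all $x$ and $v$. Hence
\begin{equation}\label{grad}
-\tfrac1s\,d_x\log w\in K_x\qquad\mbox{for all }x\in\mathbb H^2 .
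\end{equation}

The series $\sum_{\gamma\in\Gamma}w(\gamma^{-1}x)$ converges locally uniformly, because $s_0>h_{vol}(F)$. So do the series of its derivatives, because each derivative of $w$ is bounded by a constant times $w$. Choose $a_*\in S$ with trivial stabiliser in $\Gamma$, and define
\[
p_\gamma(x)=\frac{w(\gamma^{-1}x)}{\sum_{\gamma'}w(\gamma'^{-1}x)},\qquad\mu_x=\sum_\gamma p_\gamma(x)\,\delta_{\gamma a_*}.
\]
This is a smooth equivariant map as in Step 1.

\step{3} The pointwise estimate.

At a point $x$, let $\zeta_\gamma=-\frac1s\,d_x\log(w\circ\gamma^{-1})$ and $\bar\zeta=\sum p_\gamma\zeta_\gamma$. By \eqref{grad} we have $\zeta_\gamma\in K_x$, and $dp_\gamma=-s\,p_\gamma(\zeta_\gamma-\bar\zeta)$. Take $a_0\notin\Gamma a_*$ and order $\Gamma$ according to the position of $\gamma a_*$ in the interval $S\setminus\{a_0\}$. Then
\[
\mu^*\Omega=\sum_{\gamma<\gamma'}dp_\gamma\wedge dp_{\gamma'}
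=s^2\sum_{\gamma<\gamma'}p_\gamma p_{\gamma'}\,(\zeta_\gamma-\bar\zeta)\wedge(\zeta_{\gamma'}-\bar\zeta).
\]
For fixed $\zeta_\gamma$ the last sum depends continuously on the probability vector $(p_\gamma)\in\ell^1(\Gamma)$, so Lemma~\ref{polygon} applies to it by approximation. In local coordinates the coefficient of $\mu^*\Omega$ is therefore at most $s^2|K_x|/(2c)$, while the Holmes--Thompson density is $|K_x|/\pi$. By \eqref{euler},
\[
|\chi|\leq\frac{\pi s^2}{2c}\,\vol(F).
\]
We conclude by letting $s$ decrease to $h_{vol}(F)$.
\end{proof}

\section{Finsler surfaces built from squares and triangles}\label{sec5}

Mahler's inequalities are equalities for parallelograms and for triangles. We obtain the upper bounds of Theorem~\ref{thm3} from flat cone surfaces whose unit balls have these shapes. Square-celled and triangulated surfaces were developed as discrete models for the Holmes--Thompson area by Cossarini \cite{Cos}.

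\subsection{Layered tilings of the plane}

Let $(d_j)_{j\geq1}$ be a sequence with values in $\{4,5\}$, and let $r\geq3$. We construct a tiling of the plane by quadrilaterals whose vertices are arranged in cyclically ordered levels.
\begin{itemize}
\item Level $0$ consists of one vertex $o$. It is joined to $r$ children, which form level $1$.
\item A vertex of level $j\geq1$ with $i\in\{1,2\}$ parents is joined to $d_j-i\geq2$ consecutive children in level $j+1$. Its last child is also the first child of the next vertex of level $j$, and no other children are shared.
\end{itemize}
Every new vertex has one or two parents, so the construction continues indefinitely. Two consecutive vertices of level $j\geq1$ have a common parent and a common child, and these four vertices bound a tile. Thus the vertices of each tile have levels $j-1,j,j+1,j$. A vertex of level $j\geq1$ with $i$ parents is the top of $i-1$ tiles, the bottom of $d_j-i-1$ tiles, and a side vertex of two tiles.

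Let $a_j$ be the number of vertices of level $j$. For $j\geq2$ exactly $a_{j-1}$ of them have two parents. Counting all children of each vertex except the last, we find
\begin{equation}\label{rec}
a_{j+1}=(d_j-2)\,a_j-a_{j-1}\qquad(j\geq2).
\end{equation}

To obtain closed surfaces we use a special case of a theorem of Edmonds, Ewing and Kulkarni \cite{EEK}: the orientation preserving hyperbolic triangle group $\Delta(l_1,l_2,l_3)$ has a torsion free subgroup of index $2\operatorname{lcm}(l_1,l_2,l_3)$.

\subsection{Proof of Theorem~\ref{thm3}}

The lower bounds follow from Proposition~\ref{lower}. Every closed orientable surface of genus at least $2$ covers the surface of genus $2$. Passing to a finite cover preserves $h_{vol}$ and multiplies $\vol$ and $\chi$ by the degree. It is therefore enough to prove the upper bounds in genus $2$, where $\hh(g_0)^2=4\pi$.

\step{1} A reversible example.

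Take $r=4$, with $d_j=5$ for odd $j$ and $d_j=4$ for even $j$. Around each tile the degrees of the vertices alternate between $4$ and $5$. Cut each tile along both diagonals, and realise the four pieces as hyperbolic triangles with angles $\frac\pi2$ at the centre, $\frac\pi4$ at the vertex of degree $4$, and $\frac\pi5$ at the vertex of degree $5$. The plane becomes a complete simply connected hyperbolic surface, that is, $\mathbb H^2$, and the tiling is invariant under $\Delta(2,4,5)$. This group has orbifold Euler characteristic $-\frac1{20}$. Its torsion free subgroup of index $40$ gives a surface of genus $2$ made of $80$ triangles, hence of $20$ tiles.

We now identify each tile with the unit square, and let $F_*$ be the norm $|v_1|+|v_2|$ on it. The co-ball has area $4$, so $\vol(F_*)=20\cdot\frac4\pi=\frac{80}{\pi}$. The level extends to a continuous function $u$ on the plane which is affine on each square, and $du\leq F_*$.

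Over one period, the recursion \eqref{rec} has a transfer matrix of determinant $1$ and trace $2\cdot3-2=4$. So $a_j=O(e^{h_*j})$ with $h_*=\frac12\log(2+\sqrt3)$, and
\begin{equation}\label{ex1}
\frac{h_*^2\,\vol(F_*)}{4\pi}=\frac{5}{\pi^2}\log^2(2+\sqrt3).
\end{equation}

\step{2} An irreversible example.

Take $r=3$, with $d_j=5$ for $j\equiv2 \pmod 3$ and $d_j=4$ otherwise. Cut each tile along the diagonal from its top to its bottom, and colour each vertex by its level modulo $3$. Every triangle has one vertex of each colour. The vertex $o$ now has degree $6$, and a vertex of level $j\geq1$ has degree $2d_j-2$. So the three colours have degrees $6,6,8$. As in Step 1, this is the tiling of $\mathbb H^2$ by triangles with angles $\frac\pi3,\frac\pi3,\frac\pi4$, and the colouring is invariant under $\Delta(3,3,4)$. This group has orbifold Euler characteristic $-\frac1{12}$. Its torsion free subgroup of index $24$ gives a surface of genus $2$ made of $48$ triangles.

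We make the triangles Euclidean and equilateral, and direct the edges from colour $i$ to colour $i+1$. On each triangle let $F_*$ be the asymmetric norm whose unit ball is the convex hull of the three directed edge vectors. In coordinates in which these vectors are $(1,0)$, $(0,1)$ and $(-1,-1)$, the triangle has area $\frac12$. The co-ball has vertices $(1,1)$, $(1,-2)$ and $(-2,1)$, and area $\frac92$. Hence $\vol(F_*)=48\cdot\frac9{4\pi}=\frac{108}\pi$. Along a directed edge the level changes by $1$ or by $-2$, so its piecewise affine extension $u$ again satisfies $du\leq F_*$.

This time the transfer matrix of \eqref{rec} over one period has trace $2\cdot2\cdot3-(2+2+3)=5$. So $a_j=O(e^{h_*j})$ with $h_*=\frac13\log\frac{5+\sqrt{21}}2$, and
\begin{equation}\label{ex2}
\frac{h_*^2\,\vol(F_*)}{4\pi}=\frac{3}{\pi^2}\log^2\frac{5+\sqrt{21}}2 .
\end{equation}

\step{3} Smoothing.

In both examples the surface carries a flat metric with cone angles larger than $2\pi$. The norms on two adjacent cells agree when the cells are unfolded into the plane, so $F_*$ is parallel away from the cone points. Give the surface the smooth structure of the underlying Riemann surface. Near a cone point the flat metric is $|z|^\beta|dz|$ with $\beta>0$. Hence $F_*$ extends, by zero over the cone points, to a continuous function on $TQ$ which is fibrewise convex and positively homogeneous.

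By fibrewise smoothing, a partition of unity on $Q$, and the addition of a small Riemannian norm, we find Finsler metrics $F_l\geq F_*$ which converge to $F_*$ uniformly on compact subsets of $TQ$. In the first example they can be taken reversible. The co-balls converge uniformly, so $\vol(F_l)\to\vol(F_*)$.

Since $du\leq F_*\leq F_l$, every vertex $x$ of the universal cover satisfies $d_{F_l}(o,x)\geq u(x)$. The orbit of $o$ under the deck group consists of vertices, and therefore $h_{vol}(F_l)\leq h_*$. The upper bounds of the theorem now follow from \eqref{ex1} and \eqref{ex2}. \qed

\section{Irreversible metrics and the Busemann--Hausdorff volume}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Fix a Riemannian metric $g$ on $Q$ and $\eta\in(0,1)$. By smoothing $1-\frac\eta2$ times the distance from a point, we obtain a smooth function $u$ with $|du|<1$ everywhere and $|du|>1-\eta$ outside a set of volume less than $\eta$. Consider the Randers metric $F(v)=|v|+du(v)$.

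Its unit cosphere bundle is the translate by $du$ of that of $g$. Regard $u$ as a function on the unit cosphere bundle of $g$, and let $\lambda$, $R$ and $\phi^t$ refer to $g$. The geodesic flow of $F$ is then conjugate to the Reeb flow of $\lambda+du$. The map $x\mapsto\phi^{u(x)}(x)$ is a diffeomorphism, because $1+du(R)>0$, and it pulls $\lambda$ back to $\lambda+du$. Hence $h_{top}(F)=h_{top}(g)$.

On the other hand the unit ball of $F$ is an ellipsoid of $g$-volume $v_n(1-|du|^2)^{-(n+1)/2}$. So
\[
\vol^{BH}(F)=\int_Q(1-|du|^2)^{\frac{n+1}2}\,d\vol_g\leq\eta+(2\eta)^{\frac{n+1}2}\vol(g),
\]
which tends to zero with $\eta$.
\end{proof}

\section{Conclusion}\label{sec7}

For the Holmes--Thompson volume, locally symmetric metrics do not solve the Finsler minimal entropy problem, and neither does any other metric with Anosov geodesic flow. We have not determined the exact value of the infimum. On surfaces our best examples are singular and have polygonal unit balls, which leads to the first question.

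\medskip
\noindent\textbf{Question 1:} What are the values of $\kappa(Q)$ and $\kappa_{rev}(Q)$ for a surface $Q$? Do they depend on the genus, and are they attained by flat cone surfaces like those of Section~\ref{sec5}?
\medskip

By Manning's inequality the lower bounds of Theorem~\ref{thm3} also hold for the topological entropy. Our smoothing procedure, however, controls only the volume entropy.

\medskip
\noindent\textbf{Question 2:} Do the upper bounds of Theorem~\ref{thm3} hold for the topological entropy?
\medskip

In high dimensions the lower bounds of \cite{AASS} are of order $n^{-1/2}$, while Theorem~\ref{thm2} says only that $\kappa_{rev}(Q)<1$.

\medskip
\noindent\textbf{Question 3:} For closed hyperbolic $n$-manifolds $Q$, is $\kappa_{rev}(Q)$ bounded below by a positive constant independent of $n$?

\end{document}
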